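\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The Calabi conjecture on the complement of ample divisors with normal crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a projective manifold of dimension $n$ and let $D$ be a simple normal crossing divisor with $k<n$ components, each of them ample. We prove that every semipositive form in $2\pi(c_1(X)-[D])$ is the Ricci form of a complete K\"ahler metric on $X\setminus D$, which can be chosen in any class coming from $H^{1,1}(X,\R)$. When $D$ is anticanonical this gives complete Calabi--Yau metrics, and settles the case of Yau's problem singled out by Collins and Li. No relation between the classes of the components is assumed and no model metric at infinity is used. The proof rests on a monotonicity formula for the minimum of the Kempf--Ness function on the sublevel sets of a potential.
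\end{abstract}

\section{Introduction}

Let $X$ be a connected projective manifold of complex dimension $n$ and let $D=D_1+\dots+D_k$ be a simple normal crossing divisor. Our standing hypothesis is that each $D_i$ is ample and that $1\le k<n$. Choose a defining section $s_i$ of $D_i$ and a Hermitian metric of positive curvature in which $|s_i|\le1$. With $\ddc=i\partial\bar\partial$, write
\[
U=X\setminus D,\qquad x_i=-\log|s_i|^2,\qquad t=\sum x_i,\qquad \alpha=1+\frac kn .
\]
We prove the following version of the Calabi conjecture on $U$.

\begin{theorem}\label{main}
Let $\rho$ and $\gamma$ be smooth closed real $(1,1)$-forms on $X$, with $\rho$ representing $2\pi(c_1(X)-[D])$.
\begin{itemize}
\item There is a K\"ahler metric $\omega=\gamma+\ddc\phi$ on $U$ with $\Ric(\omega)=\rho$ and
\[
C^{-1}t^\alpha-C\le\phi\le C(t^\alpha+1).
\]
\item If $\rho\ge0$, this metric is complete, and the ball of radius $l$ about a fixed point has volume comparable to $l^{2nk/(n+k)}$ as $l\to\infty$.
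\end{itemize}
\end{theorem}

\begin{corollary}\label{CY}
Let $D$ be a simple normal crossing anticanonical divisor in a Fano manifold $X$, with fewer than $\dim X$ components, all ample. Then $X\setminus D$ carries a complete Ricci-flat K\"ahler metric in every class in the image of $H^2(X,\R)$.
\end{corollary}

The bound on the number of components is automatic unless $X$ is a projective space or a quadric \cite{Pet}. We show in \S\ref{questions} that Theorem \ref{main} fails when $k=n=2$.

The problem of finding complete Ricci-flat metrics on the complement of an anticanonical divisor goes back to Yau \cite{YauICM}. Tian and Yau \cite{TY} solved it for smooth $D$. Hein \cite{Hein} treated fibres of rational elliptic surfaces. Collins and Li \cite{CL} dealt with two ample components whose classes are proportional, and proposed an inductive approach to the case of $k<n$ ample components. That approach starts from a real Monge--Amp\`ere equation on a cone. Homogeneous solutions of such equations have been found by Collins--Tong--Yau \cite{CTY} and Collins--Firester--Tong \cite{CFT}. To turn them into complete metrics one would need expansions along every face of the cone. Our argument avoids this. In exchange it says less about the asymptotics than \cite{TY,CL} do in the cases they cover.

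Our starting point is Fine's description \cite{Fine} of the Calabi conjecture in terms of a moment map, and his question of whether this picture is of use on non-compact manifolds. The part of the picture we use is the convexity of the Kempf--Ness function. We consider its minimum on a sublevel set of the potential for two volume forms, the one we wish to prescribe and one of finite mass. In \S\ref{monotonicity} we show that a scale-invariant ratio of these two numbers is almost monotone in the level. This is modelled on the monotonicity formula of Collins and Tong \cite{CT} for optimal transport, although both the quantity and the proof are different.

In \S\ref{profiles} we compare plurisubharmonic (psh) functions on $U$ with convex functions of $k$ variables. The use of exponential integrability and Ko{\l}odziej's estimate for such comparisons comes from Y.~Li's work on the SYZ conjecture \cite{Li}. In \S\ref{approximate} we introduce a family of complete metrics of finite volume, parametrised by a simplex of K\"ahler classes, and select a class by a topological argument. The main estimate is proved in \S\ref{estimate}. In \S\ref{limit} we obtain $\omega$ as a limit. For smooth $D$, Tian--Yau metrics have been exhibited as rescaled limits of K\"ahler--Einstein metrics in \cite{BG,LLV}.

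\subsection*{Notation}

Put $x=(x_1,\dots,x_k)\colon U\to\R^k_+=[0,\infty)^k$ and $|a|=\sum|a_i|$. The forms $\omega_i=\ddc x_i$ and $\omega_X=\ddc t$ extend to K\"ahler forms on $X$. By the Lefschetz theorem each $D_I=\bigcap_{i\in I}D_i$ is connected. We write $Y=D_1\cap\dots\cap D_k$ and $m=n-k=\dim Y$.

By the $\ddc$-lemma, $\rho$ is the Ricci form of a volume form $\theta$ on $U$ for which $e^{-t}\theta$ is smooth and positive on $X$. Adding a multiple of $t$ to $\phi$, we may assume that $\gamma=-\beta$ with $0\le\beta\le B\omega_X$. The equation to solve is then $(\ddc\phi-\beta)^n=\mu\theta$ for some constant $\mu>0$. The letters $c,C$ denote positive constants which depend only on these fixed data. We call such constants \emph{uniform}.

\section{Plurisubharmonic functions and their profiles}\label{profiles}

\subsection{Comparison with a convex function}

For $a\in\R^k_+$ let $Q(a)=\{a_i\le x_i\le a_i+1\text{ for all }i\}\subset U$. In coordinates adapted to $D$ one sees that $\theta(Q(a))\le C$. Near $Y$ the $s_i$, written in unitary frames, are part of a smooth coordinate system. So where all the $a_i$ are large, $x_*\theta$ has density $c_0+O(\max e^{-a_i/2})$ for a constant $c_0>0$. It follows that
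\begin{equation}\label{volume}
|x_*\theta-c_0\,da|\,(\{|a|\le r\})\le Cr^{k-1}\qquad(r\ge1).
\end{equation}

Fix holomorphic coordinates $z_1,\dots,z_n$, centred at a point of $Y$ and defined near the closed polydisc of radius $2$, in which $D_i=\{z_i=0\}$.

\begin{definition}
Let $\psi$ be psh on $U$. Its \emph{profile} $u_\psi\colon\R^k_+\to\R$ is the mean of $\psi$ over
\[
\{|z_i|^2=e^{-a_i}\text{ for }i\le k,\quad |z_j|\le1\text{ for }j>k\}.
\]
We say that $\psi$ has \emph{slope at most $L$ at scale $r$} if it agrees on $\{t\le2r\}$ with $L(t+f)$, for some $\omega_X$-psh function $f$ on $X$.
\end{definition}

The profile is convex, and $x=a+O(1)$ on the set over which we average. If $\psi$ is continuous and $|\psi|\le M$ on $\{t\le3r\}$, then $\psi$ has slope at most $2M/r$ at scale $r$. To see this, take $\max(\psi,\,2Mt/r-5M)$ and extend it across $\{t=3r\}$ by the second entry.

\begin{lemma}\label{compare}
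Suppose $\psi$ has slope at most $L$ at a scale $r\ge C$, and let $u=u_\psi$. Then, for $|a|,|a'|\le r$,
\begin{enumerate}
\item[(i)] $|u(a)-u(a')|\le CL(1+|a-a'|)$;
\item[(ii)] $\psi\le u(x)+CL$ on $\{t\le r\}$;
\item[(iii)] $\int_{Q(a)}e^{c(u(a)-\psi)/L}\,\theta\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\psi=t+f$ everywhere. Let $F(a)$ be the maximum of $f$ on the compact set $\{x_i\ge a_i\text{ for all }i\}\subset X$. Put $\lambda_i=e^{a_i}|s_i|^2$ and $P=\sum\log(1+\lambda_i)$, and choose $A$ with $A\omega_i\ge2\omega_X$ for all $i$. At a maximum point of $f-AP$ we have $\omega_X+A\ddc P\ge0$. Since $k<n$, some complex tangent line at this point is annihilated by all the $\nabla s_i$. On this line
\[
\ddc P=-\sum\frac{\lambda_i}{1+\lambda_i}\,\omega_i .
\]
Hence every $\lambda_i\le1$ at the maximum point, and so $f\le F(a)+AP$ on $X$. This gives
\begin{equation}\label{Flip}
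|F(a)-F(a')|\le C(1+|a-a'|).
\end{equation}

For each $I$, cover $D_I$ by finitely many unit coordinate polydiscs in which $D_i=\{z_i=0\}$ for $i\in I$. We take the coordinates to be defined beyond radius $2$, and we include the chart fixed above. Given $a$, let $I=\{i:a_i\ge C_1\}$ and consider in each chart of $D_I$ the polydisc
\[
\Pi=\{|z_i|\le C_2e^{-a_i/2}\text{ for }i\in I,\quad|z_j|\le1\text{ for }j\notin I\}.
\]
If first $C_2$ and then $C_1$ are large, these polydiscs cover $\{x\ge a\}$ and their doubles lie in the charts. On the doubles $f\le F(a)+C$.

Recall that a non-positive psh function $h$ on the polydisc of radius $2$, which is at least $-M$ somewhere in the unit polydisc, satisfies $\int e^{-c_Mh}\le C_M$ on the unit polydisc (a standard consequence of \cite[Theorem 4.4.5]{Hor}). We apply this after rescaling $\Pi$ and adding a bounded local potential of $\omega_X$. It shows that the mean of $e^{c(F(a)-f)}$ is bounded on a polydisc $\Pi$ in which $f$ attains the value $F(a)$. If two charts overlap at a point of $D_I$, then their polydiscs share a definite fraction of their volumes, because the transition map multiplies each $z_i$, $i\in I$, by a unit. So the bound passes from one polydisc to the next. As $D_I$ is connected, it holds on all of them.

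On $Q(a)\cap\Pi$ the form $\theta$ is comparable to the normalised Lebesgue measure of $\Pi$. Therefore $\int_{Q(a)}e^{c(F(a)-f)}\theta\le C$. The sub-mean value inequality in the fixed chart gives $u(a)=|a|+F(a)+O(1)$. Together with \eqref{Flip} and $f\le F(x)$, this proves the three claims.
\end{proof}

\subsection{Directions in which the profile increases}

Each K\"ahler form $\omega_Y$ on $Y$ determines a vector $\zeta\in\R^k$ with positive entries $\zeta_i=\int_Y\omega_i\wedge\omega_Y^{m-1}$. Call these vectors \emph{admissible}, and let $W$ be their span. If $p\in W^\perp$ then $\sum p_i[\omega_i|_Y]=0$. For $m=1$ this is clear. For $m\ge2$ it follows by differentiating in $\omega_Y$ and applying the hard Lefschetz theorem.

Given $\omega_Y$, we can add to $x_i$ a smooth function on $X$ to obtain a function $x_i'$ for which $\omega_i'=\ddc x_i'$ restricts to a harmonic form on $Y$. Then $\sum p_i\omega_i'|_Y$ has constant trace, which is a positive multiple of $p\cdot\zeta$, and the form vanishes when $p\in W^\perp$.

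\begin{lemma}\label{increase}
Let $\psi_j$ be smooth, with profile $u_j$ and slope at most $L_j$ at scale $r_j\to\infty$. Then a subsequence of $(u_j(r_j\xi)-u_j(0))/(L_jr_j)$ converges uniformly on $\{|\xi|\le1\}$. The limit is convex, Lipschitz and non-decreasing in every admissible direction.
\end{lemma}

\begin{proof}
Convergence follows from Lemma \ref{compare}(i). Let $\xi_0$ be an interior point at which the limit is twice differentiable, with gradient $p$. Let $q$ be a quadratic polynomial which touches it strictly from above at $\xi_0$. By Lemma \ref{compare}(ii) and the definition of the profile, $\psi_j-L_jr_j\,q(x'/r_j)$ has a local maximum at points $y_j$ with $x(y_j)/r_j\to\xi_0$. At these points $\ddc q(x'/r_j)\ge0$. So $\sum\partial_iq\,\omega_i'\ge0$ on the common kernel of the $\partial x_i'$. Along a subsequence $y_j\to y\in Y$, and these kernels converge to $T_yY$. Taking the trace gives $p\cdot\zeta\ge0$. This holds for almost every $\xi_0$, which proves the lemma.
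\end{proof}

\begin{definition}
A psh function is \emph{centred at scale $r_0$} if the mean $p$ of the gradient of its profile over $[r_0,2r_0]^k$ has either all entries $\ge0$ or all entries $\le0$.
\end{definition}

\begin{lemma}\label{centred}
There is a function $\eta(r_0)$, tending to zero as $r_0\to\infty$, with the following property. If $\psi$ is smooth, is centred at scale $r_0$, and has slope at most $L$ at scale $4kr_0$, then
\[
u_\psi(a)\ge u_\psi(0)-\eta(r_0)L|a|-CLr_0\qquad\text{for all }a\in\R^k_+ .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{compare}(i) and convexity, $|\nabla u_\psi|\le CL$ on the cube. Averaging the tangent planes over the cube gives $u_\psi(a)\ge u_\psi(0)+p\cdot a-CLr_0$. This is enough if $p\ge0$. For a fixed admissible $\zeta$, Lemma \ref{increase} and an argument by contradiction show that $p\cdot\zeta\ge-o(1)L$ as $r_0\to\infty$. The entries of $\zeta$ are positive, so if $p\le0$ then $|p|\le o(1)L$.
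\end{proof}

\section{A monotonicity formula for the Kempf--Ness function}\label{monotonicity}

In this section $\phi$ is any smooth strictly psh exhaustion of $U$. Put
\[
\Omega_s=\{\phi<s\},\qquad V(s)=\int_{\Omega_s}(\ddc\phi)^n,\qquad T(s)=\int_{\Omega_s}(s-\phi)(\ddc\phi)^n ,
\]
so that $T'=V$. Choose the constant $\kappa>0$ so that $\nu=(\kappa\,\ddc t)^n$ has total mass one.

The regular values $s>\min\phi$ form an open set of full measure. For each of them, $\Omega_s$ is smooth and strictly pseudoconvex. By \cite{CKNS,GuanLi} there is a unique strictly psh function $g=g_s$, smooth up to the boundary, with
\[
(\ddc g)^n=\nu\ \text{ in }\Omega_s,\qquad g=0\ \text{ on }\partial\Omega_s .
\]
Put $H(s)=\int_{\Omega_s}(-g)\,\nu$. By the comparison principle, $H$ is non-decreasing.

For psh functions $\psi$ on $\Omega_s$ which vanish on the boundary, the Kempf--Ness function of a volume form $\tau$ is
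\[
\mathcal F_\tau(\psi)=\frac{E(\psi)}{n+1}+\int\psi\,\tau,\qquad E(\psi)=\int(-\psi)(\ddc\psi)^n .
\]
As in the compact case \cite{Fine}, it is convex along affine segments and its critical points solve $(\ddc\psi)^n=\tau$. Thus $-\frac n{n+1}T$ and $-\frac n{n+1}H$ are its minimum values for $\tau=(\ddc\phi)^n$ and $\tau=\nu$ respectively. One should think of $H$ as the radius of $\Omega_s$ in the variables $x$.

\begin{lemma}\label{hadamard}
At a regular value, $H'\ge\nu(\Omega_s)^{1+1/n}\,V^{-1/n}$.
\end{lemma}

\begin{proof}
By the implicit function theorem, $g_s$ depends smoothly on $s$ near a regular value. On the boundary write $dg=h\,d\phi$, and let $\varsigma=d^c\phi\wedge(\ddc\phi)^{n-1}$. Then $d^cg\wedge(\ddc g)^{n-1}=h^n\varsigma$. By Stokes' theorem, $\int\varsigma=V$ and $\int h^n\varsigma=\nu(\Omega_s)$. The derivative $\dot g$ satisfies $\ddc\dot g\wedge(\ddc g)^{n-1}=0$, with boundary value $-h$. Green's formula gives
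\[
H'=-\int_{\Omega_s}\dot g\,(\ddc g)^n=\int_{\partial\Omega_s}h^{n+1}\varsigma .
\]
The result follows from H\"older's inequality.
\end{proof}

\begin{proposition}\label{monotone}
Let $s$ be a regular value, and let $V_\lambda$ be the mass of $(\ddc\phi)^n$ on $\{g<-(1-\lambda)H\}$. Suppose that $\nu(\Omega_s)\ge1-\delta$ and that $V_\lambda\ge(\lambda^k-\delta)V$ for all $\lambda\in[0,1]$. Then
\[
\frac d{ds}\log\frac T{H^{k+\alpha}}\le C\delta\,\frac VT .
\]
\end{proposition}

\begin{proof}
Since $H'\ge0$, we may assume that $\delta$ is small. Take $\tau=(\ddc\phi)^n$. Optimising the inequality $\mathcal F_\tau(A\psi)\ge-\frac n{n+1}T$ over $A>0$ gives
\[
T\ge\Big(\int(-\psi)\,\tau\Big)^{1+1/n}E(\psi)^{-1/n}.
\]
Following the method of prescribed level sets of P\'olya and Szeg\H o \cite{PS}, we use the test function $\psi=\chi(g)$, where $\chi(y)=(1+y/H)_+^\alpha-1$. (To be precise, one first smooths $\chi$.) Since $(\alpha-1)(n+1)+1=k+\alpha$,
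\[
E(\psi)=\int\chi'(g)^{n+1}\,dg\wedge d^cg\wedge(\ddc g)^{n-1}
=\int_{-H}^0\chi'(y)^{n+1}\nu(\{g<y\})\,dy\le\frac{\alpha^{n+1}}{(k+\alpha)H^n}.
\]
Meanwhile
\[
\int(-\psi)\,\tau=\int_0^1\alpha\lambda^{\alpha-1}V_\lambda\,d\lambda\ge(1-C\delta)\frac{\alpha V}{k+\alpha}.
\]
Hence $(k+\alpha)T\ge(1-C\delta)HV^{1+1/n}$. With Lemma \ref{hadamard} this gives
\[
(k+\alpha)\frac{H'}H\ge(1-C\delta)\frac VT=(1-C\delta)\frac{T'}T .\qedhere
\]
\end{proof}

\section{Approximate solutions}\label{approximate}

\subsection{A simplex of complete metrics}

Let $R$ be large, put $\eps=R^{-\alpha}$, and let $b$ lie in the simplex $\Delta_R=\{b\in\R^k_+:|b|=1/R\}$. Set $\varphi_0=-2\sum\log(A+x_i/R)$. If $A$ is a large uniform constant, then
\[
\hat\omega_b=\ddc(b\cdot x+\varphi_0)-\eps\beta\ \ge\ \frac cR\,\omega_X+\sum\frac{2\,dx_i\wedge d^cx_i}{(AR+x_i)^2}.
\]
This is a complete metric of Poincar\'e type. Near a point of $X$ which lies on exactly those $D_i$ with $i\in I$, we have $\omega_X^{n-|I|}\wedge\bigwedge_{i\in I}dx_i\wedge d^cx_i\ge c\,\theta$. So, by compactness,
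\begin{equation}\label{subsolution}
\hat\omega_b^n\ge cR^{-n-k}e^{\varphi_0}\theta .
\end{equation}

We use the following theorem of Cheng--Yau and Kobayashi \cite{CY,Kob}. If $\hat\omega$ is such a metric and $F$ is bounded together with all its covariant derivatives, then $(\hat\omega+\ddc v)^n=e^{v+F}\hat\omega^n$ has a unique solution with the same bounds for which $\hat\omega+\ddc v$ is equivalent to $\hat\omega$. Apply this with $e^F=e^{\varphi_0}\theta/\hat\omega_b^n$ to obtain $v_b$, and put $\Phi_b=b\cdot x+\varphi_0+v_b$. Then
\[
(\ddc\Phi_b-\eps\beta)^n=e^{\Phi_b-b\cdot x}\theta .
\]
Yau's maximum principle and \eqref{subsolution} give
\begin{equation}\label{vlower}
v_b\ge-(n+k)\log R-C .
\end{equation}
The same principle shows that $v_{b'}\to v_b$ uniformly as $b'\to b$, because the volume forms of $\hat\omega_{b'}+\ddc v_b$ and $\hat\omega_b+\ddc v_b$ have ratio tending uniformly to one.

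Now rescale, putting $\phi=(\Phi_b-u_{\Phi_b}(0))/\eps$ and $u=u_\phi$. Then $u(0)=0$, and the complete K\"ahler metric $\omega=\ddc\phi-\beta$ satisfies
\begin{equation}\label{equation}
\omega^n=\mu\,e^f\theta,\qquad f=\eps\phi-b\cdot x,
\end{equation}
where $\log\mu=u_{\Phi_b}(0)+(n+k)\log R$.

\begin{lemma}\label{top}
We have $c\le\mu\le C$ and $\varphi_0-C\le f\le C/R$. Moreover $\int_Ue^f\theta\le CR^k$.
\end{lemma}

\begin{proof}
The function $Rf$ is bounded above, so it extends to an $\omega_X$-psh function on $X$. The profile of $t+Rf$ is $O(1)$ at the origin. By the proof of Lemma \ref{compare}, in which $F(0)$ is the supremum, this gives $f\le C/R$. Parts (i) and (iii) of that lemma show that $f\ge-C$ on at least half the volume of $\{t\le R\}$. So $\int e^f\theta\ge cR^k$. On the other hand,
\[
\mu\int_U e^f\theta\le\int_U(\ddc\phi)^n\le(\eps R)^{-n}\int_X\omega_X^n=CR^k .
\]
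Thus $\mu\le C$. By \eqref{vlower}, $\log\mu+f\ge\varphi_0-C$. This gives the lower bounds on $f$ and $\mu$, and then the last claim.
\end{proof}

\subsection{Choosing the class}

For a general $b$, nothing prevents the minimum of $\phi$ from escaping to infinity as $R$ grows. If the classes $[D_i]$ are independent, no linear function of $x$ is pluriharmonic, so this cannot be corrected by changing the potential. Instead we use the freedom in $b$.

\begin{proposition}\label{choose}
Let $r_0\ge C$ and $R\ge4kr_0$. There is a $b\in\Delta_R$ for which $\phi$ is centred at scale $r_0$. For any such $b$,
\begin{equation}\label{linear}
cR^{\alpha-1}t-CR^\alpha\le\phi\le CR^{\alpha-1}(t+1).
\end{equation}
\end{proposition}

\begin{proof}
The mean $p(b)$ of $\nabla u$ over $[r_0,2r_0]^k$ is continuous in $b$. If $b_i=0$, the convex function $u$ is bounded above as $a_i\to\infty$, so $p_i(b)\le0$. Consider the closed sets
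\[
Z_i=\{b:p_i(b)\ge0\}\cup\{b:p_j(b)\le0\text{ for all }j\}.
\]
The face of $\Delta_R$ spanned by the vertices indexed by $I$ is covered by the $Z_i$ with $i\in I$. The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} says that closed sets with this property have a common point. At such a point $\phi$ is centred.

By Lemma \ref{top}, $|\eps\phi|\le C$ on $\{t\le3R\}$. So Lemma \ref{centred} gives $\eps u(a)\ge-C\eta(r_0)|a|/R-C$. By Jensen's inequality in the fixed chart,
\[
CR^k\ge\int_Ue^f\theta\ge c\int_{\R^k_+}e^{\eps u(a)-b\cdot a}\,da\ge\frac{cR^k}{\prod(Rb_i+C\eta(r_0))}.
\]
Since each $Rb_i\le1$, this forces $Rb_i\ge c$ for all $i$ once $r_0$ is large. Now \eqref{linear} follows from the bounds on $f$ in Lemma \ref{top}.
\end{proof}

\section{The shape of the sublevel sets}\label{estimate}

From now on $b$ is chosen as in Proposition \ref{choose}.

\begin{definition}
We say that $\phi$ is \emph{$K$-round at level $s$} if $\phi\ge-s$ and
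\[
\{t\le K^{-1}s^{1/\alpha}\}\subset\Omega_s\subset\{t\le Ks^{1/\alpha}\}.
\]
\end{definition}

By \eqref{linear} there are uniform constants $C_0,K_0$ such that, with $S=C_0R^\alpha$, the function $\phi$ is $K_0$-round at all levels in $[S/2,S]$. Our main estimate carries this down to a level independent of $R$.

\begin{theorem}\label{round}
There are constants $K$ and $r_0$ such that, for all large $R$, $\phi$ is $K$-round at every level in $[r_0^{2\alpha},S]$.
\end{theorem}

The proof is by downward induction. So let $s\le S/2$ and assume that
\begin{equation}\label{hyp}
\text{$\phi$ is $K$-round at every level in $[2s,S]$.}
\end{equation}
We write $C_K$ for constants which may also depend on $K$. The constants $c,C$ remain uniform, and in particular independent of $K$. Put $w(t)=t\min(t,R)^{\alpha-1}$. From \eqref{hyp} and \eqref{linear},
\begin{equation}\label{twosided}
\phi\ge-2s,\qquad C_K^{-1}w(t)-C_Ks\le\phi\le C_K(w(t)+s).
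\end{equation}
Hence $\phi$ has slope at most $C_K(w(l)+s)/l$ at any scale $l$.

\subsection{Applying the monotonicity formula}

Let $G_\sigma=\{a\in\R^k_+:u(a)<\sigma\}$. This is a convex set containing the origin.

\begin{lemma}\label{apply}
Assume \eqref{hyp}, with $s$ sufficiently large in terms of $K$. Then at each regular value $\sigma\in[s,S]$,
\begin{enumerate}
\item[(a)] $c\vol(G_\sigma)\le V\le C\vol(G_\sigma)$;
\item[(b)] $g<-H/2$ on $x^{-1}(\frac13G_\sigma)$;
\item[(c)] $H'\ge cV^{-1/n}$;
\item[(d)] $H^{k+\alpha}\le CT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=\sigma^{1/\alpha}$, $\delta_0=r^{-1/n}$, $G=G_\sigma$ and $\Omega=\Omega_\sigma$. By \eqref{twosided}, $|a|\le C_Kr$ on $G$ and $t\le C_Kr$ on $\Omega$. At this scale $\phi$ has slope at most $L=C_K\sigma/r=C_Kr^{k/n}$. Since $u(0)=0$, Lemma \ref{compare} shows that $G\supset\{|a|\le r/C_K\}$ and $\Omega_{\sigma/2}\supset\{t\le r/C_K\}$. In particular $\nu(\Omega)\ge1-\delta_0$, and (c) follows from Lemma \ref{hadamard}.

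\emph{The mass of the dilates of $G$.} By convexity and Lemma \ref{compare}(ii),
\begin{equation}\label{dilate}
\phi\le\lambda\sigma+C_K\sigma/r\quad\text{on }x^{-1}(\lambda G),\qquad0\le\lambda\le1 .
\end{equation}
Outside $(1+\delta_0)G$ we have $u\ge(1+\delta_0)\sigma$. So, by Lemma \ref{compare}(iii), the part of $\Omega$ which does not lie over $(1+\delta_0)G$ has $\theta$-volume at most $C_Kr^ke^{-\delta_0r/C_K}\le1$. The slope bound also gives
\[
0\le\int_\Omega\big((\ddc\phi)^n-\omega^n\big)\le nB\int_\Omega\omega_X\wedge(\ddc\phi)^{n-1}\le CL^{n-1}\le C_K\delta_0r^k .
\]
Let $N$ be the measure $\mu c_0e^{-b\cdot a}da$. By \eqref{linear}, $b\cdot a\le C$ on $G$. So $N(G)$ is uniformly comparable to $\vol(G)$, which is at least $r^k/C_K$. Moreover $\lambda^{-k}N(\lambda G)$ is non-increasing in $\lambda$. Using \eqref{volume}, \eqref{equation} and $\phi\ge-2\sigma$, we obtain
\[
V\le e^{\eps\sigma}(1+C_K\delta_0)N(G),\qquad
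\int_{x^{-1}(\lambda G)}(\ddc\phi)^n\ge e^{-2\eps\sigma}(\lambda^k-C_K\delta_0)N(G).
\]
Since $\eps\sigma\le C_0$, these inequalities and \eqref{dilate} with $\lambda=1/2$ prove (a). They also show that $T\ge c\sigma V$.

\emph{The function $g$.} Comparison with $\kappa t$ gives $g\ge-C_Kr$ on $\Omega$, and $g\le\kappa(t-r/C_K)$ on $\{t\le r/C_K\}$. Thus $H\ge r/C_K$. Define
\[
\tilde g=\max(g,\,A(\phi-\sigma))\ \text{ in }\Omega,\qquad\tilde g=A(\phi-\sigma)\ \text{ outside }\Omega ,
\]
where $A=C_Kr/\sigma$ is so large that $\tilde g=g$ on $\Omega_{\sigma/2}$. This is a continuous psh function on $U$. It has slope at most $C_K$ at the scale in question. We have $\nu\le Ce^{-t}\theta$, and the complement of $\Omega_{\sigma/2}$ has $\nu$-measure at most $e^{-r/C_K}$. So Lemma \ref{compare} gives
\[
\Big|u_{\tilde g}(0)-\int_\Omega g\,\nu\Big|\le C_K,
\]
that is, $|u_{\tilde g}(0)+H|\le C_K$. By Lemma \ref{compare} for $\phi$, we have $u_{\tilde g}\le C_K$ on $G$. Convexity of $u_{\tilde g}$ and Lemma \ref{compare}(ii) now give
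\[
\tilde g\le-(1-\lambda)H+C_K\quad\text{on }x^{-1}(\lambda G).
\]
The set where $\tilde g<0$ lies in $\Omega$, and there $g\le\tilde g$. This proves (b). It also shows that $\{g<-(1-\lambda)H\}$ contains $x^{-1}((\lambda-\delta_0)G)$ when $\lambda\ge\delta_0$.

\emph{Conclusion.} We have verified the hypotheses of Proposition \ref{monotone} with $\delta=3\eps\sigma+C_K\delta_0$. As $V/T\le C/\sigma$,
\[
\frac d{d\sigma}\log\frac T{H^{k+\alpha}}\le C\eps+C_K\,\sigma^{-1-1/(n\alpha)}.
\]
The integral of the right-hand side over $[s,S]$ is at most $C$ once $s$ is large. We may integrate the inequality between any two regular values, because $T$ is locally Lipschitz and $H$ is non-decreasing. At regular values in $[S/2,S]$, \eqref{linear} and Lemma \ref{top} give $T\ge cR^{k+\alpha}$, and comparison with $\kappa t$ gives $H\le CR$. This proves (d).
\end{proof}

\subsection{The inductive step}

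Steps 3 and 4 below play the part of Caffarelli's estimates on the shape of sections of a convex potential \cite{Caf}.

\begin{proof}[Proof of Theorem \ref{round}]
Fix any $K\ge K_0$. Consider a sequence of data $(r_0,R,b,s)$ satisfying \eqref{hyp}, with $r_0\to\infty$ and $r:=s^{1/\alpha}\ge r_0^2$. We will show that, along a subsequence, $\phi$ is eventually $K_1$-round at level $s$, where $K_1$ is uniform. This suffices. Indeed, take $K=\max(K_0,K_1)$. An argument by contradiction then gives an $r_0$ for which \eqref{hyp} implies $K$-roundness at level $s$ whenever $s\ge r_0^{2\alpha}$, and the theorem follows by induction.

\medskip\noindent\emph{Step 1: the limiting profile.}
By Lemma \ref{increase}, we may assume that $u(r\xi)/s$ converges locally uniformly on $\R^k_+$. The limit $u_\infty$ is convex, vanishes at the origin, and is non-decreasing in admissible directions. By Lemma \ref{centred}, $u_\infty\ge0$. By \eqref{twosided} it grows at least linearly. So $G=\{u_\infty<2\}$ is a bounded convex neighbourhood of the origin in $\R^k_+$. Put
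\[
h_i=\sup_G\xi_i,\qquad h=\sup_G|\xi| .
\]
Choose regular values $\sigma\le2s$ with $\sigma/s\to2$. Then $r^{-1}G_\sigma\to G$. From now on $V,T,H,g$ refer to the level $\sigma$. Integrating Lemma \ref{apply}(c) over $[s,\sigma]$ gives
\begin{equation}\label{HV}
(s/H)^n\le CV .
\end{equation}
By Lemma \ref{apply}(d), $H^{k+\alpha}\le CT\le CsV$. Eliminating $H$ gives $V^\alpha\ge cs^k$, that is, $V\ge cr^k$. With Lemma \ref{apply}(a) we conclude that
\begin{equation}\label{fat}
\vol(G)\ge c,\qquad V\le Cr^k\vol(G).
\end{equation}
Note also that $\omega^n\ge c\,\theta$ over the closure of $G_\sigma$, and in a region $\{t\le CR\}$ around it, by \eqref{linear} and Lemma \ref{top}.

\medskip\noindent\emph{Step 2: pointwise lower bounds.}
Suppose that $\ell(\xi)=p\cdot\xi-q$ satisfies $\ell\le u_\infty$, with $p\in\R^k_+\setminus\{0\}$. We claim that
\begin{equation}\label{nowell}
\phi\ge s\big(\tfrac12\ell(x/r)-o(1)\big)\quad\text{uniformly on }U.
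\end{equation}
Fix $\eta>0$ and put $\ell_0(a)=s(\frac12\ell(a/r)-\eta)$. In this step primed constants may depend on $K,\ell,\eta$. First we check that, eventually,
\begin{equation}\label{gap}
u(a)-\ell_0(a)\ge c'(s+w(|a|))\quad\text{for all }a\in\R^k_+.
\end{equation}
For any fixed $A\ge1$, the left-hand side is at least $(\eta-o(1))s$ on $\{|a|\le Ar\}$, since $u_\infty\ge\max(\ell,0)$. For $|a|\ge Ar$, convexity along rays gives $u(a)\ge\frac sr(p\cdot a-(q+1)|a|/A)$, so that
\[
u-\ell_0\ge\frac u2-\frac{(q+1)s|a|}{2Ar}.
\]
Here $u\ge C_K^{-1}w(|a|)-C_Ks$ and $w(|a|)\ge cs|a|/r$. So a large choice of $A$ proves \eqref{gap}.

Let $Z=\{\phi\le\ell_0(x)\}$. For each term of the sequence, $\phi-u(x)$ is bounded, because $\Phi_b$ differs by a bounded amount from a Lipschitz function of $x$. So $\phi-\ell_0(x)$ is an exhaustion and $Z$ is compact. By \eqref{gap} and Lemma \ref{compare}(iii) at scale $\max(r,|a|)$,
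\[
\theta(Z\cap Q(a))\le C'e^{-c'\max(r,|a|)}.
\]
Since $\theta\le Ce^t\omega_X^n$, the density $1_Z\theta/\omega_X^n$ is therefore bounded in $L^{1+c''}(X)$, for some $c''>0$. Choose a smooth $F\ge1$ on $X$ which dominates this density and is bounded in the same space. By Yau's theorem \cite{Yau} there is a smooth $\chi$ with $\sup\chi=0$, such that $\omega_X+\ddc\chi$ is K\"ahler with volume form $\lambda F\omega_X^n$. Here the constant $\lambda$ lies in $[c',1]$. Ko{\l}odziej's estimate \cite{Kol} bounds the oscillation of such a solution in terms of any $L^{1+c''}$ bound on the density. Thus $\chi\ge-C'$.

Let $A'$ be a large constant. As $s/r\to\infty$ and $\sum p_i\omega_i>0$, eventually $\ddc\ell_0(x)-\beta\ge A'\omega_X$. At a minimum point of $\phi-\ell_0(x)-A'\chi$ we then have $\omega\ge A'(\omega_X+\ddc\chi)$, and so
\[
C\theta\ge\omega^n\ge (A')^nc'F\omega_X^n .
\]
If $(A')^nc'>C$, this point cannot lie in $Z$. Hence the minimum is positive, and $\phi\ge\ell_0(x)-A'C'$. This proves \eqref{nowell}.

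We apply \eqref{nowell} twice. First take $\ell=\lambda|\xi|-q(\lambda)$, where we can arrange that $q(\lambda)\to0$ as $\lambda\to0$. Next take $\ell=2(\xi_i/h_i-1)$, which lies below $u_\infty$ by convexity. We obtain, eventually,
\begin{equation}\label{box}
\phi\ge-o(s),\qquad x_i\le4h_ir\quad\text{on }\Omega_\sigma .
\end{equation}

\medskip\noindent\emph{Step 3: $G$ does not lie close to a face of the orthant.}
We show that $h_i\ge ch$ for each $i$. As $D_i$ is ample, there is a uniform $c_1>0$ for which $v=x_i-c_1t-4h_ir$ is psh. By \eqref{box}, $-v\ge c_1t$ on $\Omega_\sigma$. Put
\[
\psi_2=6\sigma g/H,\qquad\psi_1=\max(\phi-2\sigma,\ \psi_2).
\]
These functions agree near $\partial\Omega_\sigma$, and $\psi_1=\phi-2\sigma$ on $\{g<-H/2\}$. Integrating by parts,
\[
\int v\,\big((\ddc\psi_1)^n-(\ddc\psi_2)^n\big)
=\sum_{j=0}^{n-1}\int(\psi_1-\psi_2)\,\ddc v\wedge(\ddc\psi_1)^j\wedge(\ddc\psi_2)^{n-1-j}\ge0 .
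\]
With \eqref{HV} and \eqref{fat} this gives
\[
c_1\int_{\{g<-H/2\}}t\,(\ddc\phi)^n\le\Big(\frac{6\sigma}H\Big)^n\int_{\Omega_\sigma}(-v)\,\nu\le Cr^k\vol(G)\,(h_ir+1).
\]
The mean of a non-negative linear function over a convex body in $\R^k$ is at least $\frac1{k+1}$ times its supremum. So, by Lemma \ref{apply}(b) and \eqref{volume}, the left-hand side is eventually at least $cr^{k+1}\vol(G)\,h$. Letting $r\to\infty$ gives $h_i\ge ch$.

\medskip\noindent\emph{Step 4: the outer radius.}
We show that $\vol(G)^2h^m\le C$. By Step 3 and convexity, $G$ contains a point $\xi_0$ all of whose coordinates are at least $ch$. Fix a basis $\zeta^1,\dots,\zeta^l$ of $W$ made of admissible vectors. For a small uniform $c_2$, all coordinates are at least $ch$ on the convex set
\[
G'=\tfrac12(\xi_0+G)-\sum_j[0,c_2h]\,\zeta^j .
\]
Since $u_\infty$ is non-decreasing in the directions $\zeta^j$, we have $G'\subset G$. Let $\{q\le1\}$ be the John ellipsoid of $G'$, where $q\ge0$ is quadratic and vanishes at the centre. Its volume is comparable to $\vol(G)$. As $G'$ contains a translate of the ball of radius $ch$ in $W$, we have $|dq(\zeta)|\le C|\zeta|/h$ on the ellipsoid for all $\zeta\in W$. By the choice of the forms $\omega_i'$ in \S\ref{profiles}, it follows that
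\begin{equation}\label{onY}
\pm\sum\partial_iq\;\omega_i'|_Y\le\frac Ch\,\omega_X|_Y .
\end{equation}

Put $\hat q=q(x'/r)$ and work in the tube $\{\hat q\le1\}\subset U$. There
\[
\ddc\hat q=\varpi+r^{-1}\sum\partial_iq\;\omega_i',\qquad
\varpi=r^{-2}\sum\partial_i\partial_jq\;dx_i'\wedge d^cx_j' .
\]
The form $\varpi$ is semipositive of rank $k$, and $d\hat q\wedge d^c\hat q\le C\varpi$. As $r\to\infty$, the tube converges to $Y$ and the kernel of $\varpi$ converges to $TY$. The non-zero eigenvalues of $\varpi$ with respect to $\omega_X$ grow exponentially in $r$. So \eqref{onY} shows that, for a large uniform $A$ and all large $r$, the closed form
\[
\tilde\omega=\ddc\hat q+\frac A{rh}\,\omega_X
\]
is uniformly comparable to $\varpi+\omega_X/(rh)$. Consequently
\[
\tilde\omega^n\le C(rh)^{-m}r^{-2k}\det(D^2q)\,\theta,\qquad
\int_{\{\hat q\le1\}}\tilde\omega^n\le\frac C{r^nh^m\vol(G)} .
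\]
Also $\pm\ddc\chi(\hat q)\le C\tilde\omega$ for any fixed cut-off function $\chi$, and $|\phi|\le3s$ on the tube. Integrating by parts $n$ times with nested cut-offs, as in the Chern--Levine--Nirenberg inequality, gives
\[
cr^k\vol(G)\le\int_{\{\hat q\le1/2\}}(\ddc\phi)^n\le Cs^n\int_{\{\hat q\le1\}}\tilde\omega^n\le\frac{Cr^k}{h^m\vol(G)} .
\]
This is the inequality claimed. Since $m\ge1$ and $\vol(G)\ge c$, it gives $h\le C$. By \eqref{box} and \eqref{fat},
\begin{equation}\label{outer}
\Omega_\sigma\subset\{t\le C_3r\},\qquad V\le Cr^k,
\end{equation}
with $C_3$ uniform.

\medskip\noindent\emph{Step 5: the inner radius.}
Let $A=4C_3r/s$ and $\psi=\max(t-2C_3r,\ A(\phi-\sigma))$. This function equals its first entry on $\Omega_s$ and its second entry near $\partial\Omega_\sigma$. By Stokes' theorem and \eqref{outer},
\begin{equation}\label{mass}
\int_{\Omega_s}\ddc\phi\wedge\omega_X^{n-1}\le\int_{\Omega_\sigma}\ddc\phi\wedge(\ddc\psi)^{n-1}=A^{n-1}V\le Cs/r .
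\end{equation}
Let $\lambda_0$ be the number for which $\max_{|\xi|\le\lambda_0}u_\infty=1$, and let $0<\lambda<\lambda_0$. By Lemma \ref{compare}(ii), eventually $\{t\le\lambda r\}\subset\Omega_s$. Take a smooth convex $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$, and put
\[
\varsigma=\chi''(\lambda r-t)\,dt\wedge d^ct\wedge\omega_X^{n-1}.
\]
Integrate $\chi(\lambda r-t)\,\ddc\phi\wedge\omega_X^{n-1}$ by parts. Using \eqref{mass}, and the bound $\phi\le C_K(1+t)s/r$ on $\Omega_s$, we find
\[
\int\phi\,\varsigma=\int\chi\,\ddc\phi\wedge\omega_X^{n-1}+\int\phi\,\chi'\omega_X^n\le C\lambda s+o(s).
\]
The positive measure $\varsigma$ has total mass $\int\chi'\omega_X^n\le C$. Fix a small neighbourhood of a point of $D_i$ which lies on no other component. In this neighbourhood $\varsigma$ has mass at least $c$, is bounded by $C\theta$, and is supported where $x=\lambda re_i+O(1)$, with $e_i$ the $i$th basis vector. Lemma \ref{compare}(iii) and the bound $\phi\ge-o(s)$ therefore give $u_\infty(\lambda e_i)\le C\lambda$. Let $\lambda\to\lambda_0$. A convex function on a simplex attains its maximum at a vertex, so $1\le C\lambda_0$. Hence, eventually, $\{t\le cr\}\subset\Omega_s$.

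Together with \eqref{box} and \eqref{outer}, this shows that $\phi$ is $K_1$-round at level $s$ for a uniform $K_1$.
\end{proof}

\section{The complete metric}\label{limit}

\subsection{Proof of Theorem \ref{main}}

Fix $K$ and $r_0$ as in Theorem \ref{round}, and write $\phi_R,\omega_R$ for the approximate solutions. By \eqref{twosided},
\begin{equation}\label{final}
C^{-1}w(t)-C\le\phi_R\le C(w(t)+1),\qquad w(t)=t\min(t,R)^{\alpha-1}.
\end{equation}
In particular, for each $A$ there is a $C_A$ such that $At\le\phi_R+C_A$ for all large $R$. By \eqref{equation},
\begin{equation}\label{ricci}
\Ric(\omega_R)=\rho+\sum b_i\omega_i-\eps(\omega_R+\beta)\ge\rho-\eps\omega_R .
\end{equation}

\emph{Convergence.} Write $\Delta=\tr_{\omega_R}\ddc$ and $\Lambda=\tr_{\omega_R}\omega_X$. By \eqref{ricci} and the Chern--Lu inequality, $\Delta\log\Lambda\ge-\eps-C\Lambda$. Also $\Delta t=\Lambda$ and $n\le\Delta\phi_R\le n+B\Lambda$. So, for a large uniform $A$,
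\[
\Delta(\log\Lambda+At-\phi_R)\ge\Lambda-n-1 .
\]
For each large $R$, the function in brackets tends to $-\infty$ at $D$, since $\Lambda$ is bounded. At its maximum $\Lambda\le n+1$. It follows that $\Lambda\le Ce^{\phi_R}$ everywhere. With \eqref{equation} and \eqref{final}, this makes $\omega_R$ uniformly equivalent to $\omega_X$ on each compact subset of $U$.

On such a subset $\phi_R$ and its Laplacian are bounded, so the right-hand side of \eqref{equation} is bounded in a H\"older norm. Under these conditions the complex Evans--Krylov theorem \cite{Wang} gives an interior H\"older bound for the second derivatives. Schauder theory then bounds all derivatives. Hence a subsequence of the $\phi_R$ converges smoothly on compact sets to a function $\phi$. The form $\omega=\ddc\phi-\beta$ is K\"ahler and satisfies $\omega^n=\mu\theta$ for some $\mu>0$. Thus $\Ric(\omega)=\rho$, and \eqref{final} gives the stated bounds on $\phi$.

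\emph{Completeness.} Suppose that $\rho\ge0$. We use the mean value and weak Harnack inequalities \cite{SC}. On a complete manifold with $\Ric\ge-l^{-2}$, they say that for some $q>0$ and $C$ depending only on the dimension,
\[
\sup_{B_l}f_1\le C\|f_1\|_q,\qquad\|f_2\|_q\le C\inf_{B_l}f_2 .
\]
Here $f_1\ge0$ is subharmonic on $B_{4l}$, $f_2\ge0$ is superharmonic on $B_{4l}$, and $\|\cdot\|_q$ is the $L^q$ mean over $B_{2l}$.

Fix $o\in U$ and $l\ge1$. By \eqref{ricci}, for large $R$ these inequalities apply to the product of $(U,\omega_R)$ with a line, in balls centred at $(o,0)$. With $y$ the coordinate on the line, take
\[
f_1=\phi_R+C_4,\qquad f_2=\phi_R-Bt+C_5(1+16l^2-y^2).
\]
If $C_4$ and then $C_5$ are large, $f_1$ is subharmonic, $f_2$ is superharmonic, and $0\le f_1\le2f_2$ on $B_{4l}$. Hence $\phi_R\le Cl^2$ on the $\omega_R$-ball of radius $l$ about $o$. A path of $\omega$-length less than $l$ has $\omega_R$-length less than $l$ for large $R$ in our subsequence. So the $\omega$-ball of radius $l$ satisfies
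\begin{equation}\label{ball}
B_l(o)\subset\{\phi\le Cl^2\}\subset\{t\le Cl^{2/\alpha}\}.
\end{equation}
This set is compact, so $\omega$ is complete.

\emph{Volume growth.} By \eqref{ball} and \eqref{volume}, $B_l(o)$ has volume at most $Cl^{2k/\alpha}$, and $2k/\alpha=2nk/(n+k)$. For the lower bound, let $\delta(a)$ be the mean of the distance from $o$ over the set used to define the profile $u=u_\phi$. Since $\omega\le\ddc\phi$, the mean of $|\partial/\partial a_i|^2_\omega$ over this set is at most $C\partial_i^2u$. Hence $|\partial_i\delta|^2\le C\partial_i^2u$. The function $u$ is convex and $O(|a|^\alpha)$ at infinity, so the mean of $\partial_i^2u$ over $[r,4r]^k$ is at most $Cr^{\alpha-2}$. By the Poincar\'e inequality, the means of $\delta$ over $[r,2r]^k$ and $[2r,4r]^k$ differ by at most $Cr^{\alpha/2}$. Summing over dyadic $r$, the mean over $[r,2r]^k$ is at most $Cr^{\alpha/2}$. So a subset of the chart of volume at least $cr^k$ lies within distance $Cr^{\alpha/2}$ of $o$. This completes the proof of Theorem \ref{main}. \qed

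\medskip
Corollary \ref{CY} is the case $\rho=0$, since on a Fano manifold every class in $H^2(X,\R)$ has type $(1,1)$.

\subsection{Further questions}\label{questions}

The hypothesis $k<n$ cannot simply be dropped. Take $U=\{z_1z_2\ne1\}\subset\C^2$, the complement of a conic and a transverse line in the projective plane. Suppose that $\omega=\ddc\phi$ were complete and Ricci-flat, with volume form a multiple of $\theta$ and with $\phi$ comparable to $t^2$ at infinity. The proof of \eqref{ball} shows that $t$ grows at most linearly in the distance. So the volume growth is at most quadratic, and bounded subharmonic functions are constant. The harmonic function $\log|z_1z_2-1|$ has linear growth, and so has bounded gradient by the Cheng--Yau estimate. By Bochner's formula the norm of this gradient is subharmonic, hence constant. But it vanishes at the origin, a contradiction. It would be interesting to know what happens when $k=n\ge3$.

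We have not shown that the metrics of Theorem \ref{main} are unique among those with the same growth, nor that their curvature is bounded. Nor have we identified their tangent cones at infinity. Proposition \ref{monotone} suggests that the rescaled profiles converge to a function which is homogeneous of degree $\alpha$, and one would like to know when it is one of the solutions in \cite{CTY,CFT}.

Finally, the inequalities of \S\ref{monotonicity} make no use of the ampleness of the individual components. They should apply on any affine log Calabi--Yau manifold, with $k$ the largest codimension of a stratum. One can ask for an algebraic condition under which a lower bound on $T/H^{k+\alpha}$ controls the shape of the sublevel sets. This would be a candidate for the notion of stability which Fine \cite{Fine} looks for in the Calabi problem. The example above shows that, on a non-compact manifold, such a condition has to exclude something.

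\end{document}
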